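\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}
\title{Longest cycles are almost as long as longest paths\\ in highly connected graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every path of length $\ell$ in a $k$-connected graph, some cycle contains all but at most $50k^{-1/7}\ell$ of its edges.
Hence the least possible ratio of the circumference to the length of a longest path in a $k$-connected graph tends to $1$ as $k\to\infty$.
The previous lower bound, proved by Locke in 1982, tends to $2/3$.
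It also follows that any two vertices of a highly connected graph are joined by an almost longest path.
\end{abstract}

\section{Introduction}
\noindent
For a graph $G$, let $c(G)$ be its {\it circumference}, that is, the maximum length of a cycle, and let $p(G)$ be the maximum length of a path.
Erd\H{o}s and Gallai \cite{EG} bounded the number of edges of $G$ in terms of its order and either of these parameters.
Kopylov \cite{Kopylov} found the sharp bound for $2$-connected graphs of given circumference, and Luo \cite{Luo} extended it to cliques.
Stability versions were proved in \cite{FKV,FKLV,MN}, and for cliques by Ma and Yuan \cite{MY}.
The corresponding problem for paths between two prescribed vertices was treated by Fan \cite{Fan} for edges and by Ji and Ye \cite{JY} for cliques.

The central step in \cite{Kopylov} and \cite{MY} is to turn a long path into a long cycle.
P\'osa's lemma \cite{Posa62} does this when the ends of the path have large degrees, and the key lemma of \cite{MY} describes the graphs in which it narrowly fails.
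These tools guarantee a cycle of length about the sum of the two degrees, however long the path may be.
How much of a path can be turned into a cycle when it is far longer than the degrees?

This question goes back to Dirac \cite{Dirac}, who showed that $2$-connected graphs satisfy $c(G)=\Omega(\sqrt{p(G)})$. This order of magnitude is best possible.
Higher connectivity gives linear bounds. Let
\[
f(k)=\inf\{c(G)/p(G): G \text{ is $k$-connected}\}.
\]
Bondy and Locke \cite{BL} proved that $f(3)\geq 2/5$, and Locke \cite{Locke} proved that
\[
f(k)\geq \frac{2k-4}{3k-4}\qquad\text{for all }k\geq 3.
\]
The Bondy--Locke theorem is used in the work of Shapira and Thomas \cite{ST} on color-critical graphs.
A local version of it is one of the main tools in the recent linear bound of Ma, Ning and Zhao \cite{MNZ} for Smith's conjecture.

For an upper bound, join $K_k$ completely to $k+1$ disjoint copies of $K_s$.
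This graph is $k$-connected and has a Hamilton path, while every cycle misses a copy of $K_s$. So $f(k)\leq k/(k+1)$.
The work of Bondy and Locke thus left open whether $f(k)$ tends to $1$.
As far as we know, no lower bound exceeding $2/3$ was known for any $k$.
We show that the limit is $1$, and that the same is true when the cycle is replaced by a path with prescribed ends.

\begin{theorem}\label{thm:ratio}
Let $k\geq 2$ and let $G$ be a $k$-connected graph. Then
\begin{itemize}
\item[(a)] $c(G)\geq (1-50k^{-1/7})\,p(G)$, and
\item[(b)] any two distinct vertices of $G$ are joined by a path of length at least $(1-200k^{-1/7})\,p(G)$.
\end{itemize}
In particular, $\frac1{k+1}\leq 1-f(k)\leq 50k^{-1/7}$.
\end{theorem}

So the three parameters in the first paragraph agree asymptotically in every highly connected graph, with an error that does not depend on the order of the graph.
Both parts follow from our main result, Theorem~\ref{thm:main}, which finds a cycle through almost all edges of any given path.

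We have not optimized the constants, and (a) improves on Locke's bound only for large $k$.
We also do not expect the exponent $1/7$ to be best possible.
A separate argument, based on P\'osa's rotations, gives the right dependence on $k$ at the price of a logarithmic dependence on the path.

\begin{theorem}\label{thm:log}
Let $k\geq 2$ and let $P$ be a path of length $\ell\geq 1$ in a $k$-connected graph.
Then some cycle contains all but at most $(3+2\ln \ell)\ell/k$ edges of $P$.
\end{theorem}

The proof of the main result has two stages, connected by the notion of a layering, which is defined in Section~\ref{sec:notation}.
In Section~\ref{sec:system} we cover almost all of a path by disjoint cycles.
Their number is unbounded, but they meet each layer in only a few pieces.
In Section~\ref{sec:main} we merge these cycles into one.
In Section~\ref{sec:impl} we deduce Theorem~\ref{thm:ratio} and a version for several paths, prove Theorem~\ref{thm:log}, and close with a conjecture.

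\section{Notation and layerings}\label{sec:notation}

\subsection{Notation}
Graphs are finite and simple. The length of a path is its number of edges, and disjoint subgraphs have no common vertex.
To {\it remove} a subpath from a path or cycle is to delete its edges and its inner vertices.
We write $[a,b]$ for the set of integers $c$ with $a\leq c\leq b$, and call such a set an interval.
We use Menger's theorem in the following form: in a $k$-connected graph, two disjoint sets of at least $k$ vertices each are joined by $k$ disjoint paths with no inner vertex in either set.

When a path $P$ of length $\ell$ in $G$ is fixed, we name its vertices $0,1,\ldots,\ell$ in order. Its {\it first edge} is the one joining $0$ and $1$.
A {\it run} of a set $S\subseteq V(P)$ is a maximal non-empty interval contained in $S$.
A {\it link} is a path of $G$ with two distinct ends on $P$ and no inner vertex on $P$, and its ends are said to be {\it linked}.
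Thus two vertices of $P$ are linked exactly when they are adjacent in $G$ or have neighbors in the same component of $G-V(P)$.
For $S\subseteq V(P)$, let $\Gamma(S)$ consist of $S$ and all vertices linked to a vertex of $S$.
If $G$ is $k$-connected, then
\begin{equation}\label{eq:sep}
|\Gamma(S)\setminus S|\geq k\qquad\text{whenever } 0\in S \text{ and } \ell\notin\Gamma(S),
\end{equation}
because in this case $\Gamma(S)\setminus S$ separates $0$ from $\ell$.

\subsection{Layerings}
A {\it cycle system} in $G$ is a non-empty $2$-regular subgraph $F$.
Assign a non-empty interval $I(v)$ to each vertex $v$ of $G$, and for each integer $c$ let $B_c=\{v: c\in I(v)\}$.
We call this assignment an {\it $M$-layering} of $(G,F)$ if the following hold.
\begin{itemize}
\item[(L1)] $I(u)\cap I(v)\neq\emptyset$ for every edge $uv$ of $G$, and $|I(v)|=1$ for every $v\notin V(F)$.
\item[(L2)] $|B_{c-1}\cap B_{c+1}|\leq M$ for every $c$.
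\item[(L3)] The subgraph of $F$ induced by $B_c\cap V(F)$ has at most $M$ components, for every $c$.
\end{itemize}
The layers $B_c$ form a path-decomposition of $G$ in the sense of Robertson and Seymour \cite{RS}.
Their sizes are not restricted.
If $F$ has at most $M$ cycles, then setting $I(v)=\{0\}$ for all $v$ gives an $M$-layering.

\section{From a path to a layered cycle system}\label{sec:system}

The following lemma is the key to the proof.

\begin{lemma}\label{lem:system}
Let $m$ and $g$ be positive integers, and let $G$ be a $k$-connected graph with $k\geq m(g+2)$.
Let $P$ be a path of length $\ell\geq 1$ in $G$ that is not contained in a cycle.
Then $G$ has a cycle system $F$ such that
\begin{itemize}
\item[(a)] $F$ contains the first edge of $P$ and all but at most $2\ell/m$ edges of $P$,
\item[(b)] each cycle of $F$ not containing the first edge of $P$ has at least $g$ vertices, and
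\item[(c)] $(G,F)$ has a $(2m+3)$-layering.
\end{itemize}
\end{lemma}

We obtain $F$ by travelling from $0$ to $\ell$, alternately along links and backwards along $P$.
Such a route is an augmenting path in the sense of network flows. It resembles the vines of \cite{Dirac,BL,Locke}, except that its links may point in either direction.
The new point is how the route is found.
We let the set of reached vertices spread backwards along $P$ at unit speed, and we follow links only at moments when this set has at most $m$ runs.
While it has more runs it gains at least $m$ vertices per unit of time, which gives (a).
The moments at which we follow links give the layers in (c), and a delay of $g$ after each link gives (b).

\medskip

\noindent{\it Proof of Lemma~\ref{lem:system}.}
Since $G$ is $2$-connected and $P$ lies on no cycle, we have $\ell\geq2$, and $0$ is not linked to $\ell$.

We define sets $S_0\subseteq S_1\subseteq\cdots$ of vertices of $P$ and integers $t_0<t_1<\cdots$, starting with $S_0=\{0\}$ and $t_0=0$.
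Given $S_{i-1}$ and $t_{i-1}$, let $A_i=\Gamma(S_{i-1})$.
If $\ell\in A_i$, we stop and set $n=i-1$. Note that $n\geq 1$.
Otherwise, for each integer $t\geq t_{i-1}+g+1$ let
\[
S_i(t)=\{x\in V(P): 0<y-x\leq t-t_{j-1}-g \text{ for some } j\in[1,i] \text{ and } y\in A_j\}.
\]
These sets increase with $t$ and contain $S_{i-1}$. For $i=1$, the latter holds because $1\in A_1$.
When $t$ is large, $S_i(t)$ has only one run.
Let $t_i$ be the least $t\geq t_{i-1}+g+1$ for which $S_i(t)$ has at most $m$ runs, and let $S_i=S_i(t_i)$.
The definition shows that
\begin{equation}\label{eq:pred}
\ell-1,\ \ell\notin S_i,\qquad\text{and}\qquad y-1\in S_i \text{ for all } y\in A_i\setminus\{0\}.
\end{equation}

\begin{claim}\label{cl:time}
The process stops, and $t_n\leq 2\ell/m$.
\end{claim}

\begin{proof}
Suppose that $S_i$ is defined, where $i\geq1$, and let $s_i=|S_i\setminus S_{i-1}|$.
By \eqref{eq:sep} we have $|A_i\setminus S_{i-1}|\geq k$.
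By \eqref{eq:pred}, each vertex of $A_i\setminus S_i$ immediately follows a run of $S_i$, so $|A_i\setminus S_i|\leq m$.
Hence $s_i\geq k-m\geq m(g+1)$. In particular, the process stops.

If $t_{i-1}+g+1\leq t<t_i$, then at least $m$ runs of $S_i(t)$ do not contain $0$.
The vertex immediately preceding each of them belongs to $S_i(t+1)\setminus S_i(t)$.
Hence $s_i\geq m(t_i-t_{i-1}-g-1)$.
Adding the two bounds gives $t_i-t_{i-1}\leq 2s_i/m$, and the claim follows from $\sum_i s_i\leq\ell$.
\end{proof}

\begin{claim}\label{cl:route}
There are indices $0=i_0<i_1<\cdots<i_q=n$ and vertices $x_0,\ldots,x_q$, $y_1,\ldots,y_{q+1}$ of $P$ with the following properties, where $T_a=S_{i_a}$.
We have $x_0=0$ and $y_{q+1}=\ell$, and $x_a$ is linked to $y_{a+1}$ for $0\leq a\leq q$. Moreover, for $1\leq a\leq q$,
\begin{itemize}
\item[(i)] $0<y_a-x_a\leq t_{i_a}-t_{i_{a-1}}$ and $[x_a,y_a-1]\subseteq T_a$,
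\item[(ii)] $[x_a,y_a+g]\cap T_{a-1}=\emptyset$, and
\item[(iii)] $\Gamma(T_{a-1})$ contains neither $y_{a+1}$ nor any vertex of $[x_a+1,y_a-1]$.
\end{itemize}
\end{claim}

\begin{proof}
We work backwards. Put $A_0=\emptyset$.
Suppose that we have an index $i$ and a vertex $y^*\in A_{i+1}\setminus(A_i\cup S_i)$. At the start, $i=n$ and $y^*=\ell$.
Choose $x\in S_i$ linked to $y^*$.
If $i=0$, then $x=0$ and we stop.
Otherwise $x\neq 0$, since $y^*\notin A_i$.
As $x\in S_i$, there are $j\in[1,i]$ and $y\in A_j$ with
\begin{equation}\label{eq:witness}
0<y-x\leq t_i-t_{j-1}-g.
\end{equation}
Choose $j$ as small as possible, and then $y$ as small as possible.
Then $[x,y-1]\subseteq S_i$.
The set $\Gamma(S_{j-1})=A_j$ misses $[x+1,y-1]$ by the choice of $y$, and it misses $y^*$ because $A_j\subseteq A_i$.

Suppose that some $z\in S_{j-1}$ lies in $[x,y+g]$.
Then $j\geq 2$, since $x\neq 0$.
So there are $j'\in[1,j-1]$ and $y'\in A_{j'}$ with $0<y'-z\leq t_{j-1}-t_{j'-1}-g$.
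By \eqref{eq:witness} we have $0\leq z-x\leq t_i-t_{j-1}$.
Thus $0<y'-x\leq t_i-t_{j'-1}-g$, contrary to the choice of $j$.
Therefore $[x,y+g]\cap S_{j-1}=\emptyset$.

The choice of $j$ also gives $y\notin A_{j-1}$.
So $y\in A_j\setminus(A_{j-1}\cup S_{j-1})$, and we may repeat the argument with $j-1$ and $y$ in place of $i$ and $y^*$.
Numbering the resulting indices and vertices in reverse order proves the claim.
\end{proof}

For $0\leq a\leq q$ let $Q_a$ be a link from $x_a$ to $y_{a+1}$, and for $1\leq a\leq q$ let $J_a$ be the subpath of $P$ from $x_a$ to $y_a$.
Let $F$ be obtained from $P$ by removing $J_1,\ldots,J_q$ and adding $Q_0,\ldots,Q_q$.

Put $T_a=\emptyset$ for $a<0$ and $T_a=V(P)$ for $a>q$. Every $T_a$ has at most $m$ runs.
For $v\in V(P)$, let $h(v)$ be the least $a$ with $v\in T_a$.
For a vertex $v$ in a component $K$ of $G-V(P)$, let $h(v)$ be the least value of $h$ on the neighbors of $K$ in $P$.
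By Claim~\ref{cl:route}(i) and (ii), for $1\leq a\leq q$ we have
\begin{equation}\label{eq:h}
h(v)=a \text{ for all } v\in[x_a,y_a-1],\qquad\text{and}\qquad h(y_a)\geq a.
\end{equation}
Also, every inner vertex $v$ of a link $Q_a$ has $h(v)=a$, because $x_a\in T_a$ and $y_{a+1}\notin\Gamma(T_{a-1})$.

\begin{claim}\label{cl:F}
$F$ is a cycle system satisfying (a) and (b).
\end{claim}

\begin{proof}
By \eqref{eq:h}, the paths $J_a$ are edge-disjoint and avoid $0$. By \eqref{eq:pred}, they avoid $\ell$.
Different links $Q_a$ have no common inner vertex, as the values of $h$ show.
They are also distinct, since for $a<b$ both ends of $Q_a$ lie in $\Gamma(T_{b-1})$ and $y_{b+1}$ does not.
No $Q_a$ is an edge of $P$. For $a<q$ this holds because $x_a\in T_a$ lies outside $[x_{a+1},y_{a+1}+g]$, and for $a=q$ because $\ell-1\notin T_q$.

Orient $P$ from $0$ to $\ell$ and each $Q_a$ from $x_a$ to $y_{a+1}$.
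For $1\leq a\leq q$, the edge of $P$ leaving $x_a$ has been replaced by the first edge of $Q_a$, and the edge of $P$ entering $y_a$ by the last edge of $Q_{a-1}$.
So in $F$ two edges leave $0$, two edges enter $\ell$, and every other vertex has one edge entering and one leaving.
Thus $F$ is $2$-regular.
It contains the first edge of $P$, and it misses $\sum_a(y_a-x_a)\leq t_n\leq 2\ell/m$ edges of $P$. This proves (a).

An oriented cycle has as many sources as sinks, so $0$ and $\ell$ lie on the same cycle of $F$.
Any other cycle $C$ of $F$ is directed and contains at least one of the links.
Let $b\leq q$ be largest such that $C$ contains $Q_{b-1}$.
From $y_b$, the cycle $C$ follows $P$ to some vertex $x_a\geq y_b$ and then follows $Q_a$.
By the choice of $b$ we have $a\leq b-1$, so $x_a\in T_{b-1}$.
Claim~\ref{cl:route}(ii) now gives $x_a>y_b+g$. This proves (b).
\end{proof}

With the convention $h(-1)=\infty$, define
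\[
I(v)=\begin{cases}
\big[\min\{h(v-1),h(v)\}-1,\ h(v)\big] & \text{if } v\in V(P)\cap V(F),\\[2pt]
\{h(v)\} & \text{otherwise.}
\end{cases}
\]

\begin{claim}\label{cl:layering}
These intervals form a $(2m+3)$-layering of $(G,F)$.
\end{claim}

\begin{proof}
Since $h(v)\in I(v)$ for every $v$, for (L1) it suffices to consider an edge $uv$ with $a:=h(u)<h(v)$ and to show that $a\in I(v)$.
Here $0\leq a\leq q$.
By the definition of $h$, we have $v\in V(P)\setminus\{0\}$ and $v\in\Gamma(T_a)$.
If $v$ were an inner vertex of some $J_b$, then $b=h(v)>a$, contrary to Claim~\ref{cl:route}(iii). So $v\in V(F)$.
Moreover $v-1\in T_{a+1}$. This is trivial if $a=q$, and otherwise it follows from \eqref{eq:pred} and $\Gamma(T_a)=A_{i_a+1}$.
Hence $h(v-1)-1\leq a<h(v)$, as required.

If $v\in B_{c-1}\cap B_{c+1}$, then $v\in V(P)\setminus T_c$ and $v-1\in T_c$.
There are at most $m$ such vertices, which gives (L2).

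For (L3), let
\[
L=\{v\in V(P): v\in T_{c+1}\text{ or } v-1\in T_{c+1}\}\setminus T_{c-1}.
\]
This set has at most $2m$ runs.
The set $B_c\cap V(F)$ consists of $L\cap V(F)$ and, if $0\leq c\leq q$, the inner vertices of $Q_c$.
Suppose that both ends $v$ and $v+1$ of an edge of $J_a$ lie in $L$.
By \eqref{eq:h}, we have $a=h(v)\geq c$ and $a=\min\{h(v),h(v+1)\}\leq c+1$.
So only $J_c$ and $J_{c+1}$ can have edges in $P[L]$, and an inner vertex of any other $J_a$ that lies in $L$ is isolated in $P[L]$.
Removing all the paths $J_a$ therefore leaves at most $2m+2$ components of $P[L]$.
The inner vertices of $Q_c$ add at most one more.
\end{proof}

Claims~\ref{cl:F} and~\ref{cl:layering} prove Lemma~\ref{lem:system}. \qed

\section{Proof of the main result}\label{sec:main}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $k\geq 2$ and let $P$ be a path of length $\ell\geq 1$ in a $k$-connected graph $G$.
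Then some cycle of $G$ contains the first edge of $P$ and all but at most $50k^{-1/7}\ell$ edges of $P$.
\end{theorem}

\subsection{Merging the cycles of a layered system}

\begin{lemma}\label{lem:merge}
Let $M\geq 2$ be an integer and let $g=4000M^6$.
Let $F$ be a cycle system in a $g$-connected graph $G$. Suppose that every cycle of $F$ has at least $g$ vertices and that $(G,F)$ has an $M$-layering.
Give the edges $e$ of $F$ non-negative weights $w(e)$ with total $w(F)$.
Then $G$ has a cycle $C$ such that the edges of $F$ outside $C$ have total weight at most $w(F)/M$.
\end{lemma}

We merge two cycles at a time by the usual patching operation: remove a subpath from each, and join the loose ends by two disjoint paths.
The difficulty is that the removed subpaths may carry connections that are needed later.
We therefore reserve enough connections in advance, and make sure that each patch destroys only a small part of those still needed.

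\medskip

\noindent{\it Proof of Lemma~\ref{lem:merge}.}
Let $\cC$ be the set of cycles of $F$ and let $r=|\cC|$. We may assume that $r\geq 2$.
For $X\subseteq\cC$, let $V(X)$ be the set of vertices of the cycles in $X$, and call $\sigma(X)=\bigcup_{v\in V(X)}I(v)$ the {\it span} of $X$.
By (L1), the span of a single cycle is an interval.

A {\it merging sequence} is a sequence of partitions of $\cC$ that starts with the partition into singletons, and in which each step replaces two classes $X,Y$ with intersecting spans by $X\cup Y$.
The {\it window} of this step is $\sigma(X)\cap\sigma(Y)$.
All spans of classes, and hence all windows, are intervals.
Fix an integer $c$. The number of classes whose span contains $c$ is initially at most $M$, by (L3).
It decreases by one at each step whose window contains $c$, and it is unchanged at all other steps.
So in every merging sequence,
\begin{equation}\label{eq:overlap}
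\begin{gathered}
\text{each integer lies in the spans of at most $M$ classes of each partition,}\\
\text{and in the windows of at most $M$ steps.}
\end{gathered}
\end{equation}
Call a class $X$ of such a partition {\it leftmost} if $\beta=\max\sigma(X)$ is as small as possible.
A span of a class that meets $(-\infty,\beta]$ must then contain $\beta$, and one that meets $(-\infty,\beta+1]$ must contain $\beta$ or $\beta+1$. Hence
\begin{equation}\label{eq:left}
\text{at most $M$ of the spans meet $(-\infty,\beta]$, and at most $2M$ meet $(-\infty,\beta+1]$.}
\end{equation}

A {\it connector} is a path whose ends lie on different cycles of $F$ and whose inner vertices lie outside $F$.
By (L1), some integer lies in $I(v)$ for every vertex $v$ of a given connector.
We fix one such integer and call it the {\it level} of the connector.

\begin{claim}\label{cl:bundles}
Let $D=4000M^5$. There is a merging sequence $\Pi_0,\ldots,\Pi_{r-1}=\{\cC\}$ with the following property.
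If $X_j,Y_j\in\Pi_{j-1}$ are the classes merged at step $j$, then there is a family $\cB_j$ of $D$ disjoint connectors from $V(X_j)$ to $V(Y_j)$.
\end{claim}

\begin{proof}
Let $X_j$ be a leftmost class of $\Pi_{j-1}$.
By Menger's theorem there are $g=MD$ disjoint connectors from $V(X_j)$ to $V(F)\setminus V(X_j)$.
Each ends in a class whose span meets $\sigma(X_j)$, since both spans contain its level.
By \eqref{eq:left}, at least $D$ of them end in the same class $Y_j$.
\end{proof}

We fix this sequence and call the families $\cB_j$ {\it bundles}. Connectors in different bundles may intersect.
Let $N_j$ be the set of the $2D$ ends of the connectors in $\cB_j$.
We say that $\cB_j$ is {\it relevant} for a partition $\Lambda$ of $\cC$ if some subset of $\cC$ is a union of classes of $\Lambda$, is also a union of classes of $\Pi_{j-1}$, and contains exactly one of $X_j$ and $Y_j$.
A bundle that is relevant for $\Lambda$ is relevant for every refinement of $\Lambda$.

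\begin{claim}\label{cl:relevant}
Let $\Lambda\neq\{\cC\}$ be a partition in some merging sequence, let $X$ be a leftmost class of $\Lambda$, and let $\beta=\max\sigma(X)$.
Among the bundles relevant for $\Lambda$,
\begin{itemize}
\item[(i)] there is one in which every connector has exactly one end in $V(X)$, and
\item[(ii)] at most $2M$ contain a connector of level at most $\beta+1$.
\end{itemize}
\end{claim}

\begin{proof}
Let $j$ be least such that $X$ is not a union of classes of $\Pi_j$.
Then $X$ is a union of classes of $\Pi_{j-1}$ and contains exactly one of $X_j$ and $Y_j$. So $\cB_j$ satisfies (i).

For (ii), choose one connector of level at most $\beta+1$ from each relevant bundle that has one.
Regard it as an edge between the classes of $\Lambda$ containing its ends.
By \eqref{eq:left}, these edges form a multigraph on at most $2M$ classes, so it suffices to show that this multigraph is a forest.
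Suppose that it has a cycle, possibly of length one or two. Let $j$ be the largest index of a bundle used in this cycle, and let $R\subseteq\cC$ be a set showing that $\cB_j$ is relevant.
The edge from $\cB_j$ has exactly one end in $R$.
For $j'<j$, the set $X_{j'}\cup Y_{j'}$ lies within one class of $\Pi_{j-1}$, so an edge from $\cB_{j'}$ has both ends or neither end in $R$.
Thus the cycle crosses a cut exactly once, which is impossible.
\end{proof}

We now construct a second merging sequence $\Lambda_0,\ldots,\Lambda_{r-1}$.
Along with $\Lambda_i$ we maintain disjoint cycles $Z_X$ of $G$, one for each $X\in\Lambda_i$, which we call the {\it current cycles}. Initially they are the cycles of $F$.
When $X$ and $Y$ are merged at step $i$, we form $Z_{X\cup Y}$ by removing one subpath from each of $Z_X$ and $Z_Y$ and adding two paths between the loose ends.
If $[\alpha,\beta]$ is the window of this step, let
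\[
U_i=\{v\in V(G): I(v)\cap[\alpha,\beta]\neq\emptyset \text{ and } I(v)\subseteq[\alpha-1,\beta+1]\},
\]
and let $w_i$ be the total weight of the edges of $F$ with both ends in $U_i$.
We require the following of step $i$.
\begin{itemize}
\item[(S1)] Each added path is a subpath of a connector whose level lies in $[\alpha,\beta]$. We call this the level of the added path.
\item[(S2)] The removed edges of $F$ have total weight at most $w_i/(12M^2)$.
\item[(S3)] If $\cB_j$ is relevant for $\Lambda_{i-1}$, then at most $|N_j\cap U_i|/(12M)$ vertices of $N_j$ are removed.
\end{itemize}

At every stage, each vertex of $V(X)$ that has not been removed lies on $Z_X$.
By (S1) and (L1), each inner vertex $v$ of an added path lies outside $F$, and $I(v)$ is contained in the window. So at every stage
\begin{equation}\label{eq:span}
I(v)\subseteq\sigma(X)\qquad\text{for all } v\in V(Z_X).
\end{equation}
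Also, fix a vertex $v$ and some $c\in I(v)$. If $v\in U_i$, then the window of step $i$ contains $c-1$, $c$ or $c+1$. So \eqref{eq:overlap} shows that
\begin{equation}\label{eq:3M}
\text{each vertex lies in at most $3M$ of the sets $U_i$.}
\end{equation}

\begin{claim}\label{cl:step}
Let $1\leq i\leq r-1$. If the steps before step $i$ satisfy (S1)--(S3), then step $i$ can be carried out so that it satisfies them too.
\end{claim}

\begin{proof}
Let $X$ be a leftmost class of $\Lambda_{i-1}$, let $\beta=\max\sigma(X)$, and take a bundle as in Claim~\ref{cl:relevant}(i).
It was relevant at every earlier step.
By (S3) and \eqref{eq:3M}, at most $3M\cdot 2D/(12M)=D/2$ of the ends of its connectors have been removed.
So at least $D/2$ of these connectors start on $Z_X$ and end on another current cycle.
Each of them has a subpath from $Z_X$ to some other current cycle $Z_Y$ with no inner vertex on any current cycle.
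By \eqref{eq:span}, the level of the connector lies in $\sigma(X)\cap\sigma(Y)$.
So by \eqref{eq:left} there are at most $M$ possibilities for $Y$.
Fix $Y$ such that at least $D/(2M)=2000M^4$ of these disjoint subpaths end on $Z_Y$, and call them {\it candidates}.

We merge $X$ and $Y$. Their window has the form $[\alpha,\beta]$ and contains the level of every candidate.
Write $U=U_i$ and $Z=Z_X\cup Z_Y$, and let
\[
H=(B_{\alpha-2}\cap B_\alpha)\cup(B_\beta\cap B_{\beta+2}).
\]
By (L2) we have $|H|\leq 2M$.
Every vertex whose interval meets $[\alpha,\beta]$ lies in $U\cup H$.
So more than $1600M^4$ candidates have both ends in $U$.

We next count the edges $uv$ of $Z$ with $u\in U$ and $v\notin U$.
At most $4M$ of them have $v\in H$.
For the others, $I(v)$ misses $[\alpha,\beta]$, so $I(u)\cap I(v)$ is $\{\alpha-1\}$ or $\{\beta+1\}$.
Consider the first case, in which $u\in B_{\alpha-1}\cap B_\alpha$ and $v\notin B_\alpha$.
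By (L3), at most $2M$ such edges belong to $F$.
Any other such edge lies on a path added earlier, whose level must be $\alpha-1$.
It is the first or last edge of that path, because $|I(u)|\geq 2$ forces $u\in V(F)$.
By (S1) and \eqref{eq:overlap}, at most $2M$ added paths have level $\alpha-1$.
So the first case accounts for at most $6M$ edges, and by symmetry so does the second.
In total at most $16M$ edges of $Z$ leave $U$.
Hence at most $8M$ components of $Z[U\cap V(Z)]$ are paths, and at most two are cycles.
After deleting one edge from each such cycle, we have at most $8M+2$ disjoint subpaths of $Z$ whose vertex sets partition $U\cap V(Z)$.

Give the edges $e$ and vertices $v$ of these subpaths the masses
\[
\mu(e)=\frac{M\,w(e)}{w_i},\qquad \mu(v)=\sum_{j}\frac{1}{|N_j\cap U|}.
\]
Here $\mu(e)=0$ if $e\notin E(F)$ or $w_i=0$, and the sum is over those $j$ for which $v\in N_j$ and $\cB_j$ is relevant for $\Lambda_{i-1}$.
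A connector with an end in $U$ has level at most $\beta+1$.
So by Claim~\ref{cl:relevant}(ii) the total mass is at most $3M$.

Let the {\it cost} of a path be the total mass of its edges and inner vertices.
From each of our subpaths, repeatedly cut off the longest initial segment of cost at most $1/(24M)$, and continue from the next vertex.
This partitions $U\cap V(Z)$ into segments, some of which may be single vertices.
If a segment is not the last one on its subpath, then extending it to the next vertex gives a path of cost more than $1/(24M)$.
No two of these extended paths have an edge or an inner vertex in common.
So the number of segments is at most
\[
3M\cdot 24M+8M+2\leq 80M^2.
\]
There are therefore at most $(40M^2)^2=1600M^4$ pairs consisting of a segment on $Z_X$ and a segment on $Z_Y$, and some two candidates join the same pair.
In each of these two segments, remove the subpath between the ends of the two candidates. Then add the two candidates.
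The result is a single cycle $Z_{X\cup Y}$, disjoint from the other current cycles.
Condition (S1) holds, and the removed mass is at most $1/(12M)$, which gives (S2) and (S3).
\end{proof}

After $r-1$ steps we have a single cycle $C$.
By (S2) and \eqref{eq:3M}, the edges of $F$ outside $C$ have total weight at most
\[
\frac{1}{12M^2}\sum_{i=1}^{r-1} w_i\leq\frac{3M\,w(F)}{12M^2}\leq\frac{w(F)}{M}.
\]
This proves Lemma~\ref{lem:merge}. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

It remains to combine the two lemmas. Some care is needed because one cycle in Lemma~\ref{lem:system} may be short.

\medskip

\noindent{\bf Proof of Theorem~\ref{thm:main}.}
Every edge of $G$ lies on a cycle, so we may assume that $k^{1/7}>50$.
We may also assume that $P$ is not contained in a cycle.
Then its inner vertices separate its ends, so $\ell>k$.
Let
\[
m=\lfloor k^{1/7}/10\rfloor,\qquad M=3m,\qquad g=4000M^6.
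\]
Then $m\geq5$, $m\geq k^{1/7}/12$, $M\geq 2m+3$ and $k\geq(10m)^7\geq 2mg$.
It suffices to find a cycle that contains the first edge of $P$ and misses at most $3\ell/m$ edges of $P$.

Form $G^*$ from $G$ by deleting the vertices $1,\ldots,g-1$ of $P$ and adding the edge $e^*$ between $0$ and $g$, if it is absent.
Let $P^*$ be the path $0,g,g+1,\ldots,\ell$.
To {\it expand} a cycle of $G^*$ through $e^*$ is to replace $e^*$ by the path $0,1,\ldots,g$. This gives a cycle of $G$.
In particular, $P^*$ is not contained in a cycle of $G^*$.
The graph $G^*$ is $(k-g)$-connected, and $k-g\geq m(g+2)$.
So Lemma~\ref{lem:system} gives a cycle system $F$ in $G^*$, with an $M$-layering, that contains $e^*$ and misses at most $2\ell/m$ edges of $P^*$.
Let $C_0$ be the cycle of $F$ through $e^*$. All other cycles of $F$ have at least $g$ vertices.
If $F=C_0$, then we expand it and are done. So assume that $F\neq C_0$.

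\medskip
\noindent{\bf Case 1.} $C_0$ has at least $g$ vertices.
\medskip

Give weight $\ell$ to $e^*$, weight $1$ to the other edges of $P^*$ in $F$, and weight $0$ to the remaining edges of $F$.
Lemma~\ref{lem:merge} gives a cycle of $G^*$ that misses weight at most $2\ell/M<\ell$, and so contains $e^*$.
Its expansion misses at most $2\ell/m+2\ell/M\leq3\ell/m$ edges of $P$.

\medskip
\noindent{\bf Case 2.} $C_0$ has fewer than $g$ vertices.
\medskip

The graph $G^*-V(C_0)$ is a subgraph of $G$, and it is $g$-connected since $k\geq 3g$.
The layering restricts to an $M$-layering of this graph with the cycle system $F-V(C_0)$.
Apply Lemma~\ref{lem:merge} with weight $1$ on the edges of $P$ and weight $0$ elsewhere.
We obtain a cycle $C_1$ that misses at most $\ell/M$ of the edges of $P$ in $F-V(C_0)$.
Since $\ell>k\geq10g$, the length of $C_1$ is at least
\[
\ell-2g-2\ell/m-\ell/M\geq\ell/3\geq g.
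\]
The expansion of $C_0$ also has at least $g$ vertices, and it is disjoint from $C_1$.
These two cycles form a cycle system in $G$, with the $M$-layering $I(v)=\{0\}$.
Apply Lemma~\ref{lem:merge} once more, with weight $\ell$ on the first edge of $P$, weight $1$ on the other edges of $P$, and weight $0$ elsewhere.
As in Case~1, the resulting cycle contains the first edge of $P$.
It misses at most $2\ell/m+\ell/M+2\ell/M=3\ell/m$ edges of $P$. \qed

\section{Implications and the error term}\label{sec:impl}

We first extend the bound on the circumference from one path to several.

\begin{corollary}\label{cor:forest}
Let $k\geq2$ and let $G$ be a $k$-connected graph.
If $G$ contains at most $t$ disjoint paths with $N$ vertices in total, then $c(G)\geq(1-50tk^{-1/7})N$.
\end{corollary}

\begin{proof}
Let $\varepsilon=50k^{-1/7}$. We use induction on $t$, and we may assume that $t\varepsilon<1$ and $N\geq2$.
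By adding at most $t-1$ new edges to $G$, join the given paths into one path with $N$ vertices.
The new graph is $k$-connected, so by Theorem~\ref{thm:main} it has a cycle $C$ containing at least $(1-\varepsilon)(N-1)$ edges of this path.
As $C$ also has an edge outside the path, it has at least $(1-\varepsilon)N$ vertices.
If $C$ uses no new edge, which is always so when $t=1$, then we are done.
Otherwise, deleting the new edges from $C$ leaves at most $t-1$ disjoint paths of $G$ that cover $V(C)$.
By induction, $c(G)\geq(1-(t-1)\varepsilon)(1-\varepsilon)N\geq(1-t\varepsilon)N$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:ratio}.}
For (a), apply Theorem~\ref{thm:main} to a longest path.

For (b), let $p=p(G)$ and $\varepsilon=50k^{-1/7}$. We may assume that $4\varepsilon<1$.
Let $x$ and $y$ be distinct vertices.
The graph $G-y$ is $(k-1)$-connected and contains at most two disjoint paths with at least $p$ vertices in total.
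Since $100(k-1)^{-1/7}\leq3\varepsilon$, Corollary~\ref{cor:forest} gives a cycle in $G-y$ with at least $(1-3\varepsilon)p$ vertices.
As $G-y$ is connected, it has a path that starts at $x$ and contains all vertices of this cycle.
So $G+xy$ has a path of length at least $(1-3\varepsilon)p$ whose first edge is $yx$.
By Theorem~\ref{thm:main}, some cycle of $G+xy$ through $xy$ contains at least $(1-4\varepsilon)p$ edges of this path, together with at least one other edge.
Deleting $xy$ from this cycle leaves the required path. \qed

\medskip

We now turn to Theorem~\ref{thm:log}.
As in Section~\ref{sec:system}, we follow the runs of a growing set of vertices of $P$.
This time the set grows by P\'osa's rotations \cite{Posa62,Posa76}, so no additional cycles are created.

\medskip

\noindent{\bf Proof of Theorem~\ref{thm:log}.}
Let $d$ be the least number of edges of $P$ missed by a cycle.
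Then $d\leq\ell-1$, and we may assume that $d\geq1$.
We define families $\cR_0,\ldots,\cR_d$ of paths. Each member has $\ell$ as one end, and its other end, called the {\it free end}, lies on $P$.
Let $\cR_0=\{P\}$.
For $c<d$, let $\cR_{c+1}$ consist of all paths obtained from some $R\in\cR_c$, with free end $x$, by one of the following operations.
\begin{itemize}
\item {\it Retraction.} If the edge of $R$ at $x$ belongs to $P$, delete $x$.
\item {\it Rotation.} Let $Q$ be a link from $x$ to a vertex $y$, with no inner vertex on $R$. Suppose that $|x-y|\geq2$ and that $y$ is adjacent in $R$ to both $y-1$ and $y+1$.
Add $Q$, and delete the edge of $R$ at $y$ that lies between $x$ and $y$.
\end{itemize}
Each operation deletes one edge of $P$, and this edge is incident with the new free end.
So a member of $\cR_c$ misses at most $c$ edges of $P$. In particular it has at least two edges if $c<d$, and no free end equals $\ell$.
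Let $S_c$ be the set of free ends of the members of $\cR_0\cup\cdots\cup\cR_c$, and let $\rho_c$ be its number of runs.

\begin{claim}\label{cl:runs}
For $0\leq c<d$ we have $k\leq|S_{c+1}\setminus S_c|+2\rho_{c+1}$.
\end{claim}

\begin{proof}
Let $y\in\Gamma(S_c)\setminus S_c$.
Choose the least $b\leq c$ for which there are $R\in\cR_b$ and a link $Q$ from the free end of $R$ to $y$.
Every vertex of $R$ outside $P$ lies on a link that starts at an earlier free end.
So no inner vertex of $Q$ lies on $R$, by the choice of $b$.
If $y=\ell$, then $R\cup Q$ is a cycle missing fewer than $d$ edges of $P$. Thus $\ell\notin\Gamma(S_c)$.

If neither $y-1$ nor $y+1$ lies in $S_c$, then both edges of $P$ at $y$ belong to $R$, and we can rotate along $Q$.
So in all cases $y-1$ or $y+1$ lies in $S_{c+1}$.
Hence $y$ lies in $S_{c+1}\setminus S_c$, or it immediately precedes or follows a run of $S_{c+1}$.
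The claim follows from \eqref{eq:sep}.
\end{proof}

If $K$ is a run of $S_c$, define the {\it age} of the pair $(c,K)$ to be $c-b$, where $b$ is least such that $S_b$ meets $K$.

\begin{claim}\label{cl:age}
For each $a\geq0$, at most $\ell/(a+1)$ pairs $(c,K)$ with $0\leq c\leq d$ have age $a$.
\end{claim}

\begin{proof}
Let $(c,K)$ have age $a$, let $b=c-a$, and take $R\in\cR_b$ with free end $x\in K$.
Suppose first that $b\geq1$. The vertices of $S_{b-1}$ lie in other runs of $S_c$, so no edge of $P$ meets both $K$ and $S_{b-1}$.
Hence $R$ contains every edge of $P$ that meets $K$, except for the edge at $x$ deleted by the last operation.
As $x\neq0,\ell$, it follows that $R$ starts by following $P$ from $x$ until it has left $K$. This is also true when $b=0$.
So at most $|K|$ retractions move the free end to a vertex immediately outside $K$.
If $|K|\leq a$, then this vertex lies in $S_c$, which is impossible since $K$ is a run. Thus $|K|\geq a+1$.

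Two distinct pairs $(c,K)$ and $(c',K')$ of the same age have disjoint runs.
This is clear if $c=c'$. If $c<c'$ and the runs meet, then $K\subseteq K'$, and so $(c',K')$ has greater age.
All runs lie in $[0,\ell-1]$, so the claim follows.
\end{proof}

Summing Claim~\ref{cl:runs} over $c$ and using Claim~\ref{cl:age}, we obtain
\[
kd\leq\ell+2\sum_{c=1}^{d}\rho_c\leq\ell+2\sum_{a=0}^{\ell-1}\frac{\ell}{a+1}\leq(3+2\ln\ell)\ell .
\]
This proves Theorem~\ref{thm:log}. \qed

\medskip

Taking $s=k$ in the example of the introduction gives $p(G)=k^2+2k-1$ and $c(G)=k^2+k$.
So Theorem~\ref{thm:log} is best possible apart from its logarithmic factor.
We have not determined the order of $1-f(k)$, and we believe that this factor is unnecessary.

\begin{conjecture}
There is an absolute constant $C$ such that, for all $k\geq 2$, every $k$-connected graph $G$ satisfies $c(G)\geq(1-C/k)\,p(G)$.
\end{conjecture}

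\end{document}
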